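\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{The exact order of differentiability of the volume function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every real number $s$, we determine how large the set of big classes
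at which the volume is not differentiable to order $s$ can be. For
$3<s\le4$ it is a null set of Hausdorff codimension at least $4-s$, and
this bound is optimal already on threefolds. For every $s>4$ it can have
full measure in an open cone. We also compute the first variation of the
volume on the boundary of the pseudo-effective cone, and its second
variation at every big class.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A line bundle $L$ on a complex projective variety $X$ of dimension $n$
has \emph{volume}
\[
\vol(L)=\lim_{k\to\infty}\frac{n!}{k^n}\,h^0(X,kL).
\]
This invariant extends to a continuous function on the real
N\'eron--Severi space $N^1(X)$, positive exactly on the big cone, where
$\vol^{1/n}$ is concave~\cite{Laz}. The same holds on $H^{1,1}(X,\R)$ for
a compact K\"ahler manifold $X$~\cite{Bou02}.

Boucksom, Favre and Jonsson~\cite{BFJ} proved that the volume is $\cC^1$
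on the big cone of $N^1(X)$, with differential the positive product
$n\langle\al^{n-1}\rangle$; see also~\cite{LM}. This was extended to
transcendental classes by Witt Nystr\"om~\cite{WN} on projective
manifolds and by Tosatti~\cite{Tos} on K\"ahler manifolds. Cao and
Tosatti~\cite{CT} showed that the volume is locally $\cC^{1,1}$ on the big
cone and three times differentiable almost everywhere. They raised the
problem of differentiability to all orders almost everywhere.

We answer this for all real orders. Say that a function $f$ is
\emph{$\cC^s$ at $\al$} if $f(\al+\ga)=p(\ga)+O(|\ga|^s)$ for some
polynomial $p$. Given an affine subspace $W\subset H^{1,1}(X,\R)$ of
dimension $d$, let $\Sigma_s\subset W$ be the set of big classes at which
$\vol|_W$ is not $\cC^s$. By resolution of singularities, this includes the
N\'eron--Severi space of any complex projective variety.

\begin{thmA}\leavevmode
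\begin{itemize}
\item[(i)] For every compact K\"ahler manifold $X$, every $W$ and
$3<s\le4$, the set $\Sigma_s$ has zero Hausdorff measure in dimension
$d-(4-s)$. Moreover $\vol|_W$ has a Taylor expansion with remainder
$o(|\ga|^4)$ at almost every point.
\item[(ii)] For every $\ep>0$ there is a smooth projective threefold such
that, on $W=N^1(X)$, we have $\dim_H\Sigma_s\ge d-(4-s)-\ep$ for all
$3<s\le4$.
\item[(iii)] For every $n\ge6$ there are a smooth projective $n$-fold and
a nonempty open cone of big classes in $W=N^1(X)$, almost every point of
which lies in $\Sigma_s$ for all $s>4+\frac{16}{n-4}$.
\end{itemize}
In particular, all volume functions are $\cC^s$ almost everywhere if and
only if $s\le4$.
\end{thmA}

For $s\le2$ the set $\Sigma_s$ is empty by~\cite{CT}. For $2<s\le3$ it has
codimension at least one by (i), with equality for $\PP^2$ blown up at a
point. In (iii) the dimension grows as $s$ approaches $4$. We do not know
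whether varieties of bounded dimension, or a single variety, would
suffice.

Our second result gives one-sided expansions with no exceptional set. For
a big class $\al$, let $J(\al)$ be the set of prime divisors of $X$
contained in its non-K\"ahler (augmented base) locus. Let
$I(\al)\subset J(\al)$ be the set of components of the negative part of
its divisorial Zariski decomposition.

\begin{thmB}
Let $\al$ be a pseudo-effective class on a compact K\"ahler manifold $X$
of dimension $n\ge2$.
\begin{itemize}
\item[(i)] If $\al$ is not big, then
$\vol(\al+\ga)=n\max\{\langle\al^{n-1}\rangle\cdot\ga,\,0\}+o(|\ga|)$.
\item[(ii)] If $\al$ is big, then
\begin{gather*}
\vol(\al+\ga)=\vol(\al)+n\langle\al^{n-1}\rangle\cdot\ga
+\tbinom n2 q_\al(\ga)+o(|\ga|^2),\\
q_\al(\ga):=\sup_E\ \langle\al^{n-2}\rangle\cdot(\ga-E)^2.
\end{gather*}
Here $E$ runs over the $\R$-divisors on smooth birational models of $X$
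with $\ord_DE=0$ for all prime divisors $D\notin J(\al)$ of $X$, and
$\ord_DE\ge0$ for $D\in J(\al)\setminus I(\al)$.
\end{itemize}
\end{thmB}

The examples of~\cite{FLT,CT} show how irregular the two remainders can be.

Call a big class \emph{stable} if $I(\al)=J(\al)$. Stable classes form the
complement, in the big cone, of a locally finite union of convex
hypersurfaces. They include the interior of the movable cone. Parts (i)
and (iii) of Theorem~A both rest on the following convexity property.

\begin{thmC}
Every stable class has a convex neighborhood on which $\vol$ is $\cC^2$
and, for some constant $C$ and all $\ga$, the function
\[
\al\mapsto D^2\vol(\al)(\ga,\ga)+C|\ga|^2|\al|^2
\]
is convex.
\end{thmC}

\medskip
Here is an outline of the proofs. Following~\cite{BFJ}, we approximate a
big class from below by nef classes $Q$ on all models at once. The inverse
of the form $(x,y)\mapsto Q^{n-2}\cdot x\cdot y$ increases with $Q$ by the
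Hodge index theorem. It is semiconcave in $Q$ by the Hodge--Riemann
relations in bidegree $(2,2)$. We identify its limit with the inverse
Hessian of the volume, which gives Theorem~C.

In the examples, the volume has singularities $\kappa|t|^3$ along
infinitely many walls. For (ii) the walls come from the $(-2)$-curves of a
K3 surface. For (iii) they come from abelian surfaces in a power of an
elliptic curve. In the second case we cannot compute the volume. But
Theorem~C shows that such singularities never cancel, so it suffices to
compute one local contribution to each of them.

Several ingredients are borrowed. The norms of \S\ref{ss:norms} define the
usual metric on the K\"ahler cone (see~\cite{Mag}), and similar norms were
used on b-divisors by Dang and Favre~\cite{DF}. Hu and Ivaki~\cite{HI}
bound fourth derivatives of volume polynomials of polytopes by correcting
a square to a primitive class, much as in Proposition~\ref{p:F}. The use
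of split projective bundles goes back to Cutkosky and Wolfe; see
\cite{BKS,KLM,CT}. Fractal ample cones of K3 surfaces were studied by
Baragar~\cite{Bar}, and Seshadri constants on the square of an elliptic
curve by Bauer and Schulz~\cite{BS}.

\medskip
Section~\ref{s:pos} collects facts on positive products. Theorem~B is
proved in Section~\ref{s:exp}, and Theorems~C and~A(i) in
Section~\ref{s:conv}. Section~\ref{s:ex} contains the examples.

\section{Positive products and stable classes}\label{s:pos}

Until Section~\ref{s:ex}, $X$ is a connected compact K\"ahler manifold of
dimension $n\ge2$. (On a curve the volume is piecewise linear.)

\subsection{Cartier classes}
A \emph{model} is a manifold $Y$ with a projective bimeromorphic morphism
$Y\to X$. A \emph{Cartier class} is a real $(1,1)$-class on a model, and a
\emph{Cartier divisor} is an $\R$-divisor on a model. Both are identified
with their pull-backs. Every Cartier class is the sum of a class on $X$
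and an exceptional divisor. We write intersection products by
juxtaposition.

If $M$ is a product of $n-2$ nef classes and $MA^2>0$, the Hodge index
theorem says that
\begin{equation}\label{e:hodge}
Mx^2\le\frac{(MAx)^2}{MA^2}\qquad\text{for all Cartier classes }x.
\end{equation}

For a big class $\al$ on $X$, let $\sum_D\nu(\al,D)D$ be its negative
part, so that $\vol(\al-tD)=\vol(\al)$ for $0\le t\le\nu(\al,D)$. We use
the following standard facts; see~\cite[\S3]{Bou04}. The set $J(\al)$ is
finite, and $J(\beta)\subset J(\al)$ for $\beta$ near $\al$. The set
\[
\cC_D=\{\al\text{ big}: D\notin J(\al)\}
\]
is an open convex cone containing the push-forward of every K\"ahler class
on a model. Its closure in the big cone is $\{\nu(\cdot,D)=0\}$.

Thus a big class is stable iff it lies on no $\partial\cC_D$. Stable
classes form an open set on which $J$ is locally constant.

\subsection{Positive products}
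A Cartier divisor $E$ is \emph{$\al$-null} if $\ord_DE=0$ for every prime
divisor $D\notin J(\al)$ of $X$. An \emph{approximation} of $\al$ is a big
and nef class $Q=\al-N$, where $N$ is an effective $\al$-null divisor with
rational coefficients. Smaller $N$ means larger $Q$.

Some approximation is K\"ahler on a model. Approximations form a directed
set, because $\min(N,N')$ is admissible when $N$ and $N'$ are. Along this
set, $\ord_DN\to\nu(\al,D)$. If $Q_i$ runs through the approximations of
$\al_i$, then
\[
Q_1\cdots Q_p\,x_{p+1}\cdots x_n\longrightarrow
\langle\al_1\cdots\al_p\rangle\, x_{p+1}\cdots x_n
\]
for all Cartier classes $x_j$; see~\cite[\S2]{BFJ} and~\cite[\S3]{BDPP}.
When the $x_j$ are nef, the convergence is increasing. The limit is then
continuous, homogeneous, increasing and superadditive in each $\al_i$, and
it satisfies the Khovanskii--Teissier inequalities.

We write $P(\al_1)\cdots P(\al_p)$ for $\langle\al_1\cdots\al_p\rangle$,
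and extend this notation multilinearly to formal combinations of symbols
$P(\al)$ and Cartier classes. By monotonicity, the limit defining such an
expression can be taken one factor at a time. In particular
\eqref{e:hodge} remains valid for these combinations. Also
$Q\le P(\al)\le\al$ holds after multiplication by any $n-1$ nef classes or
symbols $P(\beta)$.

We have $\vol(\al)=P(\al)^n$. The differentiability theorem, applied on
each model, reads
\begin{equation}\label{e:diff}
\frac{d}{dt}\Big|_{t=0}\vol(\al+tx)=nP(\al)^{n-1}x .
\end{equation}
This is~\cite{BFJ,WN} for projective $X$ and~\cite{Tos} in general.

\begin{lem}\label{l:null}
Let $\al$ be big.
\begin{itemize}
\item[(i)] $P(\al)^{n-1}E=0$ for every $\al$-null $E$, and
$P(\al)^{n-1}D>0$ for every prime divisor $D\notin J(\al)$.
\item[(ii)] The class $\al+\sum_{D\in J(\al)}D$ is stable and has the same
volume as $\al$.
\end{itemize}
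\end{lem}

\begin{proof}
(i) is essentially in~\cite[\S4]{BFJ}. Adding an effective exceptional
divisor does not change the volume, so \eqref{e:diff} settles exceptional
$E$. If $D\in J(\al)$ and $\om$ is K\"ahler, then $\nu(\al-\ep\om,D)>0$ for
small $\ep>0$. Hence $P(\al-\ep\om)^{n-1}D=0$ by \eqref{e:diff}, and we let
$\ep\to0$. If $D\notin J(\al)$, let $Q$ be a K\"ahler approximation and
$Q'$ a larger one. With $D'$ the strict transform of $D$, we have
$Q'^{n-1}D\ge Q'^{n-1}D'\ge Q^{n-1}D'>0$.

(ii) Let $Z$ be an effective divisor on $X$ with components in $J(\al)$.
The differential $\lambda$ of $v=\vol^{1/n}$ at $\al$ satisfies
$v\le\lambda$ on the big cone, and
$\lambda(\al+Z)=v(\al)\le v(\al+Z)$ by (i). So $v$ has the same value and
differential at $\al$ and $\al+Z$. By (i), $J(\al+Z)=J(\al)$.

Now let $Z=\sum_{J(\al)}D$, and suppose $\al+Z\in\overline{\cC_D}$ for some
$D\in J(\al)$. Take a K\"ahler approximation $\al-N$, and let $N_X$ be the
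push-forward of $N$. Then $\al-N_X\in\cC_D$, so
$\al+(1-t)Z-tN_X\in\cC_D$ for $0<t\le1$. For small $t$ this contradicts the
previous paragraph.
\end{proof}

\section{Expansions at every class}\label{s:exp}

\subsection{Proof of Theorem B for big classes}
Fix $\ga$, and put $\al_t=\al+t\ga$, $P_t=P(\al_t)$, $P=P_0$ and
\[
a_t=(P_t-P)/t .
\]
Since the cones $\cC_D$ are convex, there is $t_0>0$ such that $J(\al_t)$ is
independent of $t\in(0,t_0]$ and lies between $I(\al)$ and $J(\al)$. By
Lemma~\ref{l:null},
\begin{equation}\label{e:first}
P^{n-1}a_t=P^{n-1}\ga\qquad(0<t\le t_0).
\end{equation}
If $A$ is K\"ahler on a model, then $\beta\mapsto(P(\beta)^{n-1}A)^{1/(n-1)}$
is positive and concave on the big cone. As observed in~\cite{CT}, the
gradient of $\vol$ is therefore locally Lipschitz. It also follows that
\[
\ell(x):=\frac1{n-1}\frac{d}{dt}\Big|_{t=0+}P_t^{n-1}x
\]
exists for every Cartier class $x$. Integrating \eqref{e:diff} gives the
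expansion in Theorem~B(ii) with $\ell(\ga)$ in place of $q_\al(\ga)$. The
remainder is uniform in the direction because the gradient is Lipschitz.
It remains to prove the following.

\begin{prop}\label{p:second}
We have $\ell(\ga)=q_\al(\ga)=\lim_{t\to0+}P^{n-2}a_t^2$.
\end{prop}

\begin{proof}
We first show that, for every Cartier class $x$,
\begin{equation}\label{e:weak}
\lim_{t\to0+}P^{n-2}a_tx=\ell(x).
\end{equation}
We may assume that $x$ is K\"ahler on a model. Put $m_k=P_t^kP^{n-1-k}x$.
The Khovanskii--Teissier inequalities give
\[
m_k\ge m_0^{1-\frac k{n-1}}m_{n-1}^{\frac k{n-1}}=m_0+kt\ell(x)+o(t).
\]
Superadditivity gives
\[
2^{1-n}\sum_k\tbinom{n-1}km_k\le P_{t/2}^{n-1}x
=m_0+\tfrac{n-1}2\,t\ell(x)+o(t).
\]
Hence $m_k=m_0+kt\ell(x)+o(t)$ for each $k$. The case $k=1$ is
\eqref{e:weak}.

Next take an approximation $Q=\al_{t_0}-N$, and put
$y=(Q-\al)/t_0=\ga-N/t_0$. Since $P_t^{n-1}N=0$ on $[0,t_0]$, we have
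$\ell(y)=\ell(\ga)$. The inequalities
\[
P_t\ge(1-t/t_0)P+(t/t_0)Q\ge P+ty
\]
give $P^{n-2}P_t(a_t-y)\ge0$. On the other hand $P^{n-1}(a_t-y)=0$ by
\eqref{e:first}. Subtracting, $P^{n-2}a_t^2\ge P^{n-2}a_ty$. Thus
\begin{equation}\label{e:liminf}
\liminf_{t\to0+}P^{n-2}a_t^2\ge\ell(\ga).
\end{equation}

The number $P^{n-2}a_t^2$ is the limit of $P^{n-2}(\ga-E)^2$ for
$E=(N_t-N_0)/t$, where $\al_t-N_t$ and $\al-N_0$ run through
approximations. Adding $\sum_{D\in J(\al)\setminus I(\al)}t^{-1}(\ord_DN_0)D$
makes $E$ admissible in the definition of $q_\al$, and this correction
tends to $0$. So $P^{n-2}a_t^2\le q_\al(\ga)$.

Finally let $x=\ga-E$ with $E$ admissible. Then
$P_t^{n-1}E\ge0=P^{n-1}E$, so $\ell(x)\le\ell(\ga)$. Since
$P^{n-1}(x-a_t)=0$, \eqref{e:hodge} gives
\[
P^{n-2}x^2\le2P^{n-2}a_tx-P^{n-2}a_t^2 .
\]
By \eqref{e:weak} and \eqref{e:liminf},
$P^{n-2}x^2\le2\ell(x)-\ell(\ga)\le\ell(\ga)$. Hence
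$q_\al(\ga)\le\ell(\ga)$, which closes the chain of inequalities.
\end{proof}

\subsection{Proof of Theorem B on the boundary}
Let $\al$ be pseudo-effective and not big, and let $\om$ be K\"ahler.
Taking $E=0$ shows that $q_\beta(\ga)\ge-C|\ga|^2$ for big $\beta$ near
$\al$. The volume is continuous and nonnegative, and vanishes off the big
cone. Restricting to lines, we conclude that $\vol+C'|\cdot|^2$ is convex
near $\al$. By~\cite[Theorems~23.4 and~25.6]{Roc},
\[
\vol(\al+\ga)=\max_\eta\ \eta\cdot\ga+o(|\ga|),
\]
where $\eta$ runs over the limits of gradients of $\vol$ at points tending
to $\al$. These limits include $0$ and
\[
\xi=n\langle\al^{n-1}\rangle=\lim_{\ep\to0+}nP(\al+\ep\om)^{n-1}.
\]

Every such $\eta$ is nonnegative on the pseudo-effective cone. It satisfies
$\eta\cdot\al=0$ by homogeneity, and $\eta\cdot\om\le\xi\cdot\om$ by
monotonicity. So $\eta=0$ if $\xi=0$. Otherwise, whenever $\xi\cdot\ga>0$
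the class $\al+t\ga$ is big for small $t>0$, whence $\eta\cdot\ga\ge0$.
Thus $\eta\in[0,1]\,\xi$, which proves Theorem~B(i).\qed

\section{Convexity of the Hessian}\label{s:conv}

\subsection{Hodge norms}\label{ss:norms}
For a big and nef Cartier class $R$, put
\[
\|x\|_R^2:=\frac{2(R^{n-1}x)^2}{R^n}-R^{n-2}x^2 .
\]
By \eqref{e:hodge} this is a Euclidean seminorm, and
$|R^{n-2}xy|\le\|x\|_R\|y\|_R$. We write $(\cdot,\cdot)_R$ for its inner
product. The same definition applies to $R=P(\al)$.

\begin{lem}\label{l:compare}
If $A,B$ are nef, $R=A+B$ is big and $i+j=n-2$, then
$|A^iB^jxy|\le C_n\|x\|_R\|y\|_R$ for all Cartier classes $x,y$.
\end{lem}

\begin{proof}
By continuity we may assume that $A$ and $B$ are represented by K\"ahler
forms on a model carrying $x$ and $y$. Let $\rho$ be the sum of these
forms, and represent $x,y$ by $\rho$-harmonic forms. The primitive
decomposition shows that $\|x\|_R^2$ is comparable to
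$\int|x|_\rho^2\rho^n$, with constants depending only on $n$. The integrand
of $A^iB^jxy$ is pointwise at most $C_n|x|_\rho|y|_\rho\rho^n$ in absolute
value.
\end{proof}

\begin{lem}\label{l:perturb}
Let $Q,A$ be big and nef, and $R=Q+\delta A$ with $0<\delta\le1$. Then
\[
|R^{n-1}x-Q^{n-1}x|\le C\delta\|x\|_R,\qquad
\|x\|_Q\le(1+C\delta)\|x\|_R
\]
for all Cartier classes $x$. The constant depends only on $n$, an upper
bound for $(Q+A)^n$, and positive lower bounds for $Q^n$ and $A^n$.
\end{lem}

\begin{proof}
We have $\|A\|_R\le C$ and $R^k-Q^k=\delta\sum_{i+j=k-1}AQ^iR^j$. So the
first bound follows from Lemma~\ref{l:compare}. For $i+j=n-3$, the same
lemma and \eqref{e:hodge} give
\[
AQ^iR^jx^2\le\frac{(AQ^iR^{j+1}x)^2}{AQ^{n-1}}\le C\|x\|_R^2 .
\]
Hence $-Q^{n-2}x^2\le-R^{n-2}x^2+C\delta\|x\|_R^2$. Together with the first
bound, this gives the second.
\end{proof}

\subsection{The inverse of the Lefschetz form}
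Fix a finite set $J$ of prime divisors, and let $\Omega$ be the open set of
stable classes with $J(\al)=J$. All its classes have the same null
divisors, which we simply call \emph{null}. The quotient of the space of
Cartier classes by null divisors is
\[
V=H^{1,1}(X,\R)/\operatorname{span}J .
\]
Fix $c\in V^*$. For a big and nef Cartier class $Q$, define
\[
F(Q):=\frac{2c(Q)^2}{Q^n}-\sup_x\bigl(2c(x)-\|x\|_Q^2\bigr)\in[-\infty,\infty),
\]
where $x$ runs over all Cartier classes.

Suppose $Q$ is K\"ahler on $Y$. By hard Lefschetz there is a unique class
$G$ on $Y$ with $Q^{n-2}Gx=c(x)$ for all $x$ on $Y$. By the projection
formula, this holds for all Cartier classes $x$. Splitting $G$ into a
multiple of $Q$ and a primitive class gives
\begin{equation}\label{e:FG}
F(Q)=Q^{n-2}G^2=c(G).
\end{equation}

\begin{prop}\label{p:F}
Let $Q$, $Q'$ and $Q\pm u$ be big and nef Cartier classes.
\begin{itemize}
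\item[(i)] If $Q'-Q$ is an effective null divisor, then $F(Q')\ge F(Q)$.
\item[(ii)] $\displaystyle F(Q+u)+F(Q-u)\le2F(Q)
+\frac{(n-1)(n-2)\,c(u)^2}{\min_\pm(Q\pm u)^n}$.
\end{itemize}
\end{prop}

\begin{proof}
Let $A$ be K\"ahler on a model $Y$ carrying all the data. The definition
gives $\limsup_{\delta\to0+}F(Q+\delta A)\le F(Q)$, and
Lemma~\ref{l:perturb} gives the opposite inequality for the $\liminf$. So we
may work in the K\"ahler cone of $Y$, where $F$ is smooth. If $n=2$, it is
constant there. Assume $n\ge3$.

Differentiating the equation for $G$ in a direction $u$ gives
\begin{equation}\label{e:prim}
Q^{n-3}z=0,\qquad z:=(n-2)uG+QG'\in H^{2,2}(Y,\R).
\end{equation}
Hence $F'=Q^{n-2}GG'=-(n-2)Q^{n-3}uG^2$. If $u$ is a null prime divisor of
$Y$, then $Q^{n-2}Gu=c(u)=0$. The Hodge index theorem on a resolution of
this divisor gives $Q^{n-3}G^2u\le0$. This proves (i).

For general $u$, differentiating again and using \eqref{e:prim} gives
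\[
F''=2Q^{n-2}G'^2-(n-2)(n-3)Q^{n-4}u^2G^2 ,
\]
where the last term is absent for $n=3$. For $n\ge4$, \eqref{e:prim} says
that $z$ is primitive. The Hodge--Riemann relations give
\[
0\le Q^{n-4}z^2=(n-2)^2Q^{n-4}u^2G^2-Q^{n-2}G'^2 .
\]
In all cases $F''\le\frac{n-1}{n-2}Q^{n-2}G'^2$. Since
$Q^{n-1}G'=-(n-2)c(u)$, \eqref{e:hodge} yields
\[
F''\le(n-1)(n-2)\,c(u)^2/Q^n .
\]
The minimum of $Q^n$ on a segment is attained at an endpoint, so (ii)
follows.
\end{proof}

\subsection{Uniform orthogonality}
To compute the limit of $F$ along approximations, we need orthogonality
estimates that are uniform over all models. Fix $\al\in\Omega$, put
$P=P(\al)$, and choose a K\"ahler class $\om$ on $X$ with $\om-\al$
K\"ahler.

\begin{lem}\label{l:unif}
Given $\delta,\ep>0$, every sufficiently large approximation $Q$ of $\al$
satisfies $Q^{n-1}E\le\ep\|E\|_{Q+\delta\om}$ for all effective null
divisors $E$.
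\end{lem}

\begin{proof}
Let $Q=\al-N$ with $Q^n\ge\vol(\al)/2$, and let $\|E\|_{Q+\delta\om}\le1$.
Constants below may depend on $\delta$, but not on $Q$, $E$ or the
parameter $\lambda>0$. On a model carrying $N$ and $E$, write
\[
E-\lambda N=T-T'
\]
with $T,T'$ effective and without common component. Then
$T\le E\le T+\lambda N$.

Let $M=Q^i\om^j$ with $i+j=n-2$. Lemma~\ref{l:compare} bounds $|ME^2|$ and
$M\om E$. The number $M\om^2$ is bounded below by the Khovanskii--Teissier
inequalities. Using $MTT'\ge0$, then \eqref{e:hodge} and $0\le T\le E$, we
get
\begin{align*}
\lambda M(Q-\al)T&=MT(T-T'-E)\le M(T-E/2)^2-ME^2/4\\
&\le\frac{(M\om E)^2}{4M\om^2}-\frac{ME^2}4\le C .
\end{align*}
Thus $MQT\le M\om T+C/\lambda$. Summing over $i$ gives
$Q^{n-1}T\le\om^{n-1}T+C/\lambda$.

For $D\in J$, the bound on $\om^{n-1}E$ bounds $\ord_DE$, whereas
$\ord_DN\ge\nu(\al,D)>0$ by stability. So $T$ is exceptional once $\lambda$
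exceeds a constant, and then $\om^{n-1}T=0$. We obtain
\[
Q^{n-1}E\le\lambda Q^{n-1}N+C/\lambda .
\]
Fix $\lambda$ large. Since
$Q^{n-1}N=Q^{n-1}\al-Q^n\to P^{n-1}\al-P^n=0$, the lemma follows.
\end{proof}

For $R$ big and nef, or $R=P$, define a nonnegative quadratic form on $V$ by
\[
g_R(\ga):=\inf_{E\text{ null}}\|\ga+E\|_R^2 .
\]
Since $\al$ is stable,
\begin{equation}\label{e:gq}
g_P(\ga)=2(P^{n-1}\ga)^2/P^n-q_\al(\ga).
\end{equation}
In particular $q_\al$ is a quadratic form on $V$.

\begin{prop}\label{p:limit}
For each $\ga$, we have
$\lim_{\delta\to0+}\limsup_Q|g_{Q+\delta\om}(\ga)-g_P(\ga)|=0$, where $Q$
runs through the approximations of $\al$.
\end{prop}

\begin{proof}
Testing with a fixed $E$ gives the upper bound on $g_{Q+\delta\om}(\ga)$.
For the lower bound, fix a small $t>0$ with $\al\pm t\ga\in\Omega$. Let
$Q_\pm$ be approximations of $\al\pm t\ga$, and put
\[
R=Q+\delta\om,\qquad a_\pm=\pm(Q_\pm-Q)/t .
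\]
Both $a_+$ and $a_-$ differ from $\ga$ by null divisors. Below, $o(1)$ refers
to taking the limit first along $Q,Q_\pm$, and then as $\delta\to0$. All
norms are $\|\cdot\|_R$.

By Lemmas~\ref{l:perturb} and~\ref{l:unif}, there is $\theta=o(1)$ such that
$0\le R^{n-1}E\le\theta\|E\|$ for all effective null $E$. For such $E$ it
follows that $\|E\|^2\le-2R^{n-2}E^2$ once $\theta$ is small. Write an
arbitrary null divisor as $E=E_+-E_-$, with $E_\pm$ effective and without
common component. Then
\begin{equation}\label{e:parts}
\|E_+\|^2+\|E_-\|^2\le-2R^{n-2}(E_+^2+E_-^2)\le-2R^{n-2}E^2\le2\|E\|^2 .
\end{equation}

The classes $R\pm ta_\pm=Q_\pm+\delta\om$ are nef. So for effective null $E$,
\[
R^{n-2}a_+E\ge-\theta\|E\|/t,\qquad R^{n-2}a_-E\le\theta\|E\|/t ,
\]
and therefore $|R^{n-2}a_+E|\le(\|a_+-a_-\|+\theta/t)\|E\|$. With
\eqref{e:parts}, this gives
\[
|(a_+,E)_R|\le\bigl(2\|a_+-a_-\|+o(1)\bigr)\|E\|
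\]
uniformly over all null $E$. Completing the square, we find
\[
g_R(\ga)\ge\|a_+\|^2-4\|a_+-a_-\|^2-o(1)
=\|a_t\|_P^2-4\|a_t-a_{-t}\|_P^2-o(1),
\]
where $a_t=(P(\al+t\ga)-P)/t$ as before.

Now let $t\to0$. By \eqref{e:first} and Proposition~\ref{p:second}, applied
to $\pm\ga$, we have $\|a_{\pm t}\|_P^2\to g_P(\ga)$. Also
\[
\|(a_t+a_{-t})/2\|_P^2=\lim_{Q_\pm}\|(Q_+-Q_-)/2t\|_P^2\ge g_P(\ga).
\]
The parallelogram law gives $\|a_t-a_{-t}\|_P\to0$, which proves the lower
bound.
\end{proof}

\subsection{Proof of Theorem C}
For $\al\in\Omega$, let $\Phi_c(\al)$ be the supremum of $F(Q)$ over the
approximations of $\al$. By Proposition~\ref{p:F}(i) it is also their limit,
so $\Phi_c(\al)\le2c(\al)^2/\vol(\al)$. The function $\Phi_c$ is locally
bounded below: if $\al-N$ is K\"ahler on a model, then
$\beta\mapsto F(\beta-N)$ is continuous near $\al$.

The average of approximations of $\al\pm\eta$ is an approximation of $\al$.
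So Proposition~\ref{p:F}(ii) gives, locally uniformly on $\Omega$,
\begin{equation}\label{e:semi}
\Phi_c(\al+\eta)+\Phi_c(\al-\eta)-2\Phi_c(\al)\le C\,c(\eta)^2 .
\end{equation}
Hence $\Phi_c$ is locally the sum of a concave function and a quadratic
one. In particular it is locally Lipschitz.

Put $g_P^*(c)=\sup_\ga(2c(\ga)-g_P(\ga))$. Passing to the limit in the
definition of $F$ with $x$ fixed gives
\begin{equation}\label{e:Phi}
\Phi_c(\al)\le2c(\al)^2/\vol(\al)-g_P^*(c).
\end{equation}
Thus $g_P^*(c)$ is finite for all $c$, so $g_P$ is positive definite on $V$.
By Proposition~\ref{p:limit} there are classes $R_k=Q_k+\delta_k\om$, with
$\delta_k\to0$ and $R_k^n\to\vol(\al)$, such that $g_{R_k}\to g_P$. Then
$F(R_k)$ tends to the right-hand side of \eqref{e:Phi}. But $R_k$
approximates $\al+\delta_k\om$, so
$F(R_k)\le\Phi_c(\al+\delta_k\om)\to\Phi_c(\al)$. Therefore \eqref{e:Phi} is
an equality.

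Let $H_\al:V\to V^*$ be the symmetric operator associated with $q_\al$. By
homogeneity of the volume, $H_\al\al=P^{n-1}$. As $g_P$ is definite,
\eqref{e:gq} shows that $H_\al$ is invertible. The computation behind
\eqref{e:FG} now gives
\[
\Phi_c(\al)=c(H_\al^{-1}c).
\]
So $H_\al$ is locally Lipschitz in $\al$. By Theorem~B, $n(n-1)H_\al$ is
almost everywhere the derivative of the Lipschitz map $\nabla\vol$. Hence
$\vol$ is $\cC^2$ on $\Omega$.

Finally put $\Delta_\pm=H_{\al\pm\eta}^{-1}-H_\al^{-1}=O(|\eta|)$. Then
\[
H_{\al+\eta}+H_{\al-\eta}-2H_\al=-H_\al(\Delta_++\Delta_-)H_\al+O(|\eta|^2).
\]
By \eqref{e:semi} with $c=H_\al\ga$, the value of this form at $\ga$ is at
least $-C|\ga|^2|\eta|^2$.\qed

\subsection{Proof of Theorem A(i)}
The boundaries in $W$ of the convex sets $\cC_D\cap W$ form a locally finite
family in the big cone, and have dimension at most $d-1$. Away from them
$J$ is locally constant on $W$. There, Lemma~\ref{l:null}(ii) translates a
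neighborhood into the stable set without changing the volume. By Theorem~C,
each second partial derivative of $\vol|_W$ is then locally a difference of
convex functions.

Convex functions have second-order expansions almost everywhere, by
Alexandrov's theorem. Integrating twice gives the fourth-order expansion at
almost every big class. Almost every other point of $W$ has a neighborhood
on which the volume vanishes.

Let $f$ be one of these convex functions, and let $\mu=\Delta f$, a positive
Radon measure. The set of points $x$ with
\[
\limsup_{r\to0}r^{-(d-4+s)}\mu(B(x,r))=\infty
\]
has zero Hausdorff measure in dimension $d-4+s$ \cite[Theorem~6.9]{Mat}.
At any other point $x$, subtract a supporting affine function, so that
$f\ge0=f(x)$. The mean of $f$ on the sphere of radius $r$ about $x$ is
\[
c_d\int_0^r\mu(B(x,\rho))\rho^{1-d}\,d\rho=O(r^{s-2}).
\]
As $f$ is nonnegative and subharmonic, $f(x+\ga)=O(|\ga|^{s-2})$.
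Integrating twice, $\vol|_W$ is $\cC^s$ at every point where this holds for
all the finitely many functions $f$.\qed

\section{Optimality}\label{s:ex}

\subsection{Split projective bundles}
Let $S$ be a smooth projective variety with effective divisors
$D_1,\dots,D_k$. Let $X$ be the fiber product over $S$ of the bundles
$\PP(\cO\oplus\cO(D_i))$, with tautological classes $\xi_i$. To a class
$\beta+\sum\lambda_i\xi_i$ with $\beta\in N^1(S)$ and $\lambda_i>0$ we attach
the \emph{box} $\beta+\sum[0,\lambda_i]D_i\subset N^1(S)$.

For an integral class, the space of sections is the direct sum of the
spaces $H^0(S,\beta+\sum j_iD_i)$ with $0\le j_i\le\lambda_i$. Their
dimensions increase with each $j_i$. Riemann sums and continuity therefore
give the standard formula
\begin{equation}\label{e:box}
\vol_X\Bigl(\beta+\sum\lambda_i\xi_i\Bigr)=\frac{(\dim X)!}{(\dim S)!}
\int_{\prod[0,\lambda_i]}\vol_S\Bigl(\beta+\sum t_iD_i\Bigr)dt .
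\end{equation}

\begin{lem}\label{l:box}
Suppose that a box meets the interior of the movable cone of $S$, and that
each of its facets either meets the big cone or misses the pseudo-effective
cone. Then the corresponding class on $X$ is stable.
\end{lem}

\begin{proof}
The hypotheses persist for nearby rational classes. The stable base locus
of such a class is invariant under $(\C^*)^k$. So each of its divisorial
components is either pulled back from $S$, or one of the $2k$ invariant
horizontal divisors, which correspond to the facets.

A rational point of the box in the interior of the movable cone rules out
the first kind. A rational big point on a facet rules out the divisor of
that facet. For all these divisors $\nu$ vanishes near our class, so they
are not in $J$. The remaining facets are at positive distance from the
pseudo-effective cone, so their divisors have $\nu>0$.
\end{proof}

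\subsection{Proof of Theorem A(ii)}
Let $p$ be a large prime. By~\cite[Corollary~2.9]{Mor}, every even lattice of
signature $(1,2)$ is the N\'eron--Severi lattice of a projective K3 surface.
Let $S$ be one with lattice
\[
6p^2x^2-2y^2-2p^2z^2 .
\]
This form is anisotropic and represents $-2$. Every vector of square $-2$
has $y\equiv\pm1\bmod p^2$. So two distinct $(-2)$-curves satisfy
$C\cdot C'\equiv\pm2\bmod2p^2$. The value $2$ would make $C+C'$ isotropic,
hence
\begin{equation}\label{e:far}
C\cdot C'\ge2p^2-2 .
\end{equation}

Choose coordinates $(t,z)\in\R\times\C$ on $N^1(S)$ in which the
intersection form is $t^2-|z|^2$ and the positive $t$-axis contains a very
ample divisor $H$. Each $(-2)$-curve has the form
\[
C=\sqrt2\,(\cos\varphi_C,e^{i\psi_C})/\sin\varphi_C,\qquad0<\varphi_C<\pi/2 .
\]
The isotropic class $(1,e^{i\psi})$ is nef exactly when $\psi$ lies in the
complement $\Lambda$ of the disjoint arcs $I_C=\{|\psi-\psi_C|<\varphi_C\}$.

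The orthogonal group of an anisotropic lattice acts cocompactly on the
hyperbolic plane. Hence the stabilizer $\Gamma$ of the nef chamber acts
cocompactly on this chamber, which is bounded by the disjoint geodesics
$C^\perp$. So $\Gamma$ is convex cocompact, and its limit set is the Cantor
set $\Lambda$. We need three of its properties.

First, $\Lambda$ is Ahlfors regular, of some dimension $\delta$ \cite{Sul}.

Second, $\delta\to1$ as $p\to\infty$. Indeed, if
$\varphi_C\le\varphi_{C'}$ and the two arcs are at distance $K\varphi_C$, then
\[
\frac{C\cdot C'}2=1+\frac{\cos(\varphi_C+\varphi_{C'})
-\cos(\varphi_C+\varphi_{C'}+K\varphi_C)}{\sin\varphi_C\sin\varphi_{C'}}
\le1+\frac{\pi^2}4K(K+2).
\]
By \eqref{e:far}, the Newhouse thickness $T$ of $\Lambda$ tends to infinity
with $p$, and $\delta\ge\log2/\log(2+1/T)$ by~\cite[\S4.2]{PT}.

Third, every point of the chamber is at bounded distance from its boundary.
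Follow the geodesic ray toward a point $\psi\in\Lambda$ which is not an
endpoint of an arc. We find infinitely many $C$ such that $\psi$ is within
$O(\varphi_C)$ of an endpoint of $I_C$. For $\tau>1$, let $\Lambda_\tau$ be
the set of $\psi\in\Lambda$ lying within $\varphi_C^\tau$ of an endpoint of
$I_C$ for infinitely many $C$. The mass transference principle
\cite[Theorem~3]{BV} states that, in an Ahlfors $\delta$-regular space,
raising the radii in a limsup set of balls of full measure to the power
$\tau$ leaves a set of dimension at least $\delta/\tau$. Thus
$\dim_H\Lambda_\tau\ge\delta/\tau$.

Now let $X=\PP(\cO\oplus\cO(H))$, so $d=4$. Consider the open set of boxes
$[t_-,t_+]\times\{z\}$ with $z\ne0$, $t_-<0$ and $(t_+,z)$ ample. By
\eqref{e:box}, $\vol_X$ is there the sum of an analytic function and a
positive multiple of $|z|^3b(\arg z)$, where
\[
b(\psi)=\int_\R\bigl(\vol_S(t,e^{i\psi})-(t^2-1)\mathbf 1_{t\ge1}\bigr)dt .
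\]
Clearly $b=0$ on $\Lambda$.

Let $\psi\in I_C$ be at distance $r$ from $\Lambda$, and write
$\varphi=\varphi_C$. The class $x=(t,e^{i\psi})$ is nef for
$t\ge t_1:=\cos(\varphi-r)/\cos\varphi$. For $\cos r\le t\le t_1$ its positive
part is $x+\frac12(x\cdot C)C$, and
\[
\vol_S(x)=t^2-1+\frac{(t\cos\varphi-\cos(\varphi-r))^2}{\sin^2\varphi}.
\]
This vanishes at $t=\cos r$. Integrating, we obtain
\[
b(\psi)=\tfrac13\tan\varphi\,\sin^3r-\tfrac13(1-\cos r)^2(2+\cos r).
\]
For small $\varphi$ and $r=\varphi^\tau$, this is comparable to $r^{3+1/\tau}$.

If $b$ is $\cC^s$ at $\psi_0\in\Lambda$, then $b(\psi)=O(|\psi-\psi_0|^s)$,
because zeros of $b$ accumulate at $\psi_0$. For $\psi_0\in\Lambda_\tau$ this
forces $s\le3+1/\tau$. Letting $\tau$ decrease to $1/(s-3)$, we get
$\dim_H\Sigma_s\ge3+\delta(s-3)$ for $3<s\le4$. It remains to take $p$
large.\qed

\subsection{Blowing up a power of an elliptic curve}
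Let $\zeta=e^{2\pi i/3}$, $\fo=\Z[\zeta]$ and $A=(\C/\fo)^g$. We identify
$N^1(A)$ with the space of Hermitian forms on $\C^g$, so that the kernel of a
primitive linear form $l$ on $\fo^g$ has class $|l|^2$. The ample classes
are the positive definite forms, and the pseudo-effective classes are the
semidefinite ones. Let $S$ be the blow-up of $A$ at the origin, with
exceptional divisor $e$, and put
\[
v(L,\sigma):=\vol_S(L-\sigma e).
\]
We first exhibit a cubic singularity when $g=2$.

\begin{lem}\label{l:surface}
Let $g=2$ and $L=a_1|x|^2+a_2|y|^2+a_3|x-y|^2$ with $a_i>0$. Put
$\mu=a_1+a_2+a_3$ and $\Theta=\sqrt3\im(x\bar y)$. If $\sigma>\mu$ and $\chi$
is a polynomial, then as $c\to0$,
\[
\int_0^\sigma\chi(r)\,v(L+c\Theta,r)\,dr=c_0+c_2c^2+\chi(\mu)|c|^3+O(c^4),
\]
with $c_0,c_2$ independent of $c$, and locally uniformly in the data.
\end{lem}

\begin{proof}
Let $C_1,C_2,C_3$ be the elliptic curves $x=0$, $y=0$ and $x=y$. Let $C_4$ be
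$x+\zeta y=0$ if $c\ge0$, and $x+\bar\zeta y=0$ if $c<0$. Its class is
$\frac12(C_1+C_2+C_3)\pm\Theta$. Thus $L+c\Theta=\sum b_iC_i$, with
$b_i=a_i-|c|/2$ for $i\le3$ and $b_4=|c|$.

Any two of these curves meet only at the origin, and transversally. So their
strict transforms $\tilde C_i$ are disjoint $(-1)$-curves. With
$\rho=\sum b_i-r$ we have $L+c\Theta-re=\sum b_i\tilde C_i+\rho e$. For
$0\le\rho\le\sum b_i$, the divisor $\sum\min(b_i,\rho)\tilde C_i+\rho e$ is nef
and orthogonal to the remaining part. So it is the positive part of the
Zariski decomposition. Its square is $3\rho^2-\sum(\rho-b_i)_+^2$. Hence, for
all $r\ge0$,
\[
v(L+c\Theta,r)=3\bigl(\mu-\tfrac{|c|}2-r\bigr)_+^2
-\bigl(\mu-\tfrac{3|c|}2-r\bigr)_+^2-\sum_{i\le3}(\mu-a_i-r)_+^2 .
\]
Put $\Psi(t)=\int_0^t\chi(r)(t-r)^2dr$, so that $\Psi'''=2\chi$. Up to a
constant, the integral equals $3\Psi(\mu-|c|/2)-\Psi(\mu-3|c|/2)$. Expanding
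at $\mu$ gives the result.
\end{proof}

Next we transfer this computation to higher dimension. For $L$ ample and an
abelian surface $B\subset A$, let $L/B$ be the quotient form on $A/B$,
obtained by minimizing $L$ over the cosets of the tangent space of $B$. Let
$\ep(L/B)$ be its Seshadri constant.

\begin{lem}\label{l:local}
Let $g\ge4$ and $0<\sigma<\ep(L/B)$. Then $L-\sigma e$ lies in the interior of
the movable cone of $S$, and
\[
v(L,\sigma)=L^g-\frac{g!}{2(g-3)!}\int_0^\sigma(\sigma-r)^{g-3}
\bigl((L|_B)^2-v(L|_B,r)\bigr)dr .
\]
\end{lem}

\begin{proof}
The hypothesis is open, so we may take $L$ and $\sigma$ rational. Let $e_B$ be
the exceptional divisor of the blow-up of $A$ along $B$. The class
$L-\sigma e_B$ is the sum of the nef class $L-L/B$ and the pull-back of an
ample class on the blow-up of $A/B$ at the origin. So it is nef, and it is
ample by openness.

Let $m$ be large and divisible. Then $mL\otimes\mathcal I_B^{m\sigma}$ is
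globally generated and has no $H^1$. Its sections have no common zero off
$B$, and a general one has multiplicity exactly $m\sigma$ at the origin. As
$B$ has codimension at least two, this proves the first claim.

Let $B'$ be the $L$-orthogonal complement of $B$. The isogeny
$B\times B'\to A$ pulls $mL$ back to an exterior product. It identifies the
subscheme defined by $\mathcal I_B^{m\sigma}$ with
$B\times\operatorname{Spec}(\cO_{B',0}/\mathfrak m^{m\sigma})$. We thus get a
surjection
\[
H^0(A,mL)\to H^0(B,mL|_B)\otimes\cO_{B',0}/\mathfrak m^{m\sigma}.
\]
A section vanishes to order at least $m\sigma$ at the origin iff, for each
monomial of degree $j<m\sigma$ on $B'$, its coefficient vanishes to order at
least $m\sigma-j$ at $0\in B$. The number of conditions is therefore
\[
\sum_{j<m\sigma}\tbinom{j+g-3}{g-3}
\bigl(h^0(mL|_B)-h^0(mL|_B\otimes\mathfrak m_0^{m\sigma-j})\bigr).
\]
The second factor is monotone in $j$. Multiplying by $g!/m^g$ and letting
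$m\to\infty$ gives the formula.
\end{proof}

The surfaces $B$ will come from rational approximation.

\begin{lem}\label{l:dioph}
For almost every $\eta\in\C^k$ and every $\ep>0$, there are primitive vectors
$(p,b)\in\fo^k\times\fo$, with $|b|$ arbitrarily large, such that
$|b\eta-p|\le1$ and every nonzero vector of the lattice $\fo^k+\fo\,p/b$ has
length at least $\frac13|b|^{-1/k-\ep}$.
\end{lem}

\begin{proof}
By the Borel--Cantelli lemma, almost every $\eta$ is irrational and satisfies
$|b\eta-p|\ge|b|^{-1/k-\ep}$ for all $p$ and all large $|b|$. Let $(p,b)$ be a
shortest nonzero vector of $\fo^{k+1}$ for the Hermitian form
$|x-\eta y|^2+|y|^2/T^2$, and let $\lambda$ be its length. As $T\to\infty$,
Minkowski's theorem gives $\lambda\to0$, so $|b|\to\infty$. Also
$\lambda\ge|b\eta-p|$.

Any $(x,y)\notin\fo\,(p,b)$ can be translated by $\fo\,(p,b)$ so that
$|y/b|\le1/\sqrt3$. Since $(x-yp/b,0)=(x,y)-\frac yb(p,b)$, we then have
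$|x-yp/b|\ge(1-1/\sqrt3)\lambda\ge\lambda/3$.
\end{proof}

\subsection{Proof of Theorem A(iii)}
Put $g=n-2\ge4$ and $k=n-4$. Write points of $\C^g$ as
$(x,y)\in\C^{g-1}\times\C$. Let $X\to S$ be the bundle associated with the
divisors $\{y=0\}$, pulled back from $A$, and $e$. It has dimension $n$.

Given a positive definite form $L'$ on $\C^{g-1}$ and $\theta\in\C^{g-1}$, put
\[
L_\tau=L'(x-\theta y)+\tau|y|^2 .
\]
This class is ample for $\tau>0$ and not pseudo-effective for $\tau<0$. Let
$U\subset N^1(X)$ be the set of classes whose box is
\[
\{L_\tau-\sigma e:\ \tau_-\le\tau\le\tau_+,\ \sigma_-\le\sigma\le\sigma_+\},
\]
where $\tau_-<0<\tau_+$, $\sigma_-<0$, and $L_{\tau_+}-\sigma_+e$ is not
pseudo-effective. This is a nonempty open cone with smooth coordinates
$(L',\theta,\tau_\pm,\sigma_\pm)$. Its classes are stable by
Lemma~\ref{l:box}.

For almost every $\al\in U$ we have $\theta=(\theta_1,\eta)$ with $\eta$ as in
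Lemma~\ref{l:dioph}. Fix such an $\al$, a number $\ep>0$, and a vector $(p,b)$
given by that lemma with $|b|$ large. Constants implied by $\asymp$ and
$\gtrsim$ do not depend on $b$.

\smallskip
\emph{Step 1: a nearby class and an abelian surface.}
Let $M\ge2$ be an integer, to be chosen. Pick $j\in\fo$ such that
$\theta_1'=(j+1/M)/b$ is within $1/|b|$ of $\theta_1$. Let $\al'$ be obtained
from $\al$ by replacing $\theta$ with $\theta'=(\theta_1',p/b)$. Then
$|\al'-\al|=O(1/|b|)$, so $\al'\in U$. From now on $L_\tau$ is formed with
$\theta'$.

Let $B$ be the abelian surface whose lattice has the basis
$e_1=(1,0,\dots,0)$ and $w=(j,p,b)$. Its tangent space contains the kernel
$(\theta',1)$ of $L_0$. So for $\tau>0$ the form $L_\tau/B$ is the fixed form
$L'/\C e_1$ on $\C^k$, with lattice $\fo^k+\fo\,p/b$.

The Seshadri constant of a polarized abelian variety is at least an absolute
constant times the squared length of a shortest period
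\cite[Theorem~5.3.6]{Laz}. Hence $\ep(L_\tau/B)\gtrsim|b|^{-2/k-2\ep}$,
independently of $M$. With $a=L'(e_1)$, we can therefore choose
\begin{equation}\label{e:M}
M\asymp|b|^{1/k+\ep}\qquad\text{such that}\qquad4a/M^2<\ep(L_\tau/B).
\end{equation}

\smallskip
\emph{Step 2: a local contribution.}
Write tangent vectors of $B$ as $x_0w+y_0(e_1+(M-1)w)$. Then
\[
L_\tau|_B=\frac a{M^2}|x_0-y_0|^2+\tau|b|^2|x_0+(M-1)y_0|^2 .
\]
This has the form in Lemma~\ref{l:surface}, with
\[
a_1=\tau|b|^2M,\quad a_2=\tau|b|^2M(M-1),\quad a_3=\frac a{M^2}-\tau|b|^2(M-1).
\]
Consider the rectangle
\[
[\tau_1,\tau_2]\times[\sigma_1,\sigma_2]
=\Bigl[\frac a{2|b|^2M^4},\frac a{|b|^2M^4}\Bigr]\times
\Bigl[\frac{3a}{M^2},\frac{4a}{M^2}\Bigr].
\]
On it all $a_i$ are positive, $\mu\le2a/M^2$, and Lemma~\ref{l:local} applies.

The Hermitian form
\[
\ga=\sqrt3\,\im\bigl((x_1-\theta_1'y)\,\bar y\,b/|b|\bigr)
\]
is bounded independently of $b$, and restricts on $B$ to $-|b|\Theta$. By
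Lemmas~\ref{l:surface} and~\ref{l:local}, the integral of
$v(L_\tau+h\ga,\sigma)$ over the rectangle has the form
\begin{equation}\label{e:kink}
(\text{a polynomial in }h)+\kappa|h|^3+o(|h|^3)\qquad(h\to0),
\end{equation}
where
\[
\kappa\gtrsim|b|^3(\tau_2-\tau_1)(\sigma_2-\sigma_1)M^{-2(g-3)}
\asymp|b|M^{-2g}\asymp\kappa_0:=|b|^{-1-\frac4k-2g\ep}.
\]

\smallskip
\emph{Step 3: no cancellation.}
The rest of the box of $\al'$ is the union of four boxes: the parts
$\tau\le\tau_1$ and $\tau\ge\tau_2$, and the parts of the middle strip with
$\sigma\le\sigma_1$ and with $\sigma\ge\sigma_2$.

Each satisfies the hypotheses of Lemma~\ref{l:box}. Indeed, the first three
contain ample classes, and the last meets the interior of the movable cone by
Lemma~\ref{l:local}. The sides on $\tau=\tau_-$ or $\sigma=\sigma_+$ miss the
pseudo-effective cone. Every other side contains a point with $\tau>0$ and
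$\sigma\le\sigma_2$, which is big.

By \eqref{e:box} and Theorem~C, the second derivative in $h$ of each of the
four contributions is convex up to a quadratic. So each has the form
\eqref{e:kink} with $\kappa\ge0$. Consequently $f(h)=\vol_X(\al'+h\ga)$ has
the form \eqref{e:kink} with $\kappa\gtrsim\kappa_0$.

\smallskip
\emph{Step 4: conclusion.}
By Theorem~C at $\al$, we have $f''''\ge12\kappa\delta_0-C$ as measures near
$0$, where $\delta_0$ is the Dirac mass. The neighborhood and $C$ do not depend
on $b$. Hence the central fourth difference of $f$ at $0$, with small step
$h>0$, satisfies
\[
\Delta_h^4f\ge8\kappa h^3-Ch^4 .
\]
Suppose that $\vol_X$ is $\cC^s$ at $\al$. For $h\le1/|b|$, the five classes
involved are within $O(1/|b|)$ of $\al$. Therefore
\[
\Delta_h^4f\le C'h^4+C'|b|^{-s}.
\]
Take for $h$ a small fixed multiple of $\kappa_0$. The two bounds give
$|b|^{-s}\gtrsim\kappa_0^4$. Letting $|b|\to\infty$ and then $\ep\to0$, we
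obtain
\[
s\le4+\frac{16}k=4+\frac{16}{n-4}.
\]
This completes the proof of Theorem~A.\qed

\begin{thebibliography}{BDPP}

\bibitem[Bar]{Bar} A.~Baragar, \emph{The ample cone for a K3 surface},
Canad. J. Math. \textbf{63} (2011), 481--499.

\bibitem[BKS]{BKS} T.~Bauer, A.~K\"uronya and T.~Szemberg, \emph{Zariski
chambers, volumes, and stable base loci}, J. Reine Angew. Math.
\textbf{576} (2004), 209--233.

\bibitem[BS]{BS} T.~Bauer and C.~Schulz, \emph{Seshadri constants on the
self-product of an elliptic curve}, arXiv:0806.4488.

\bibitem[BV]{BV} V.~Beresnevich and S.~Velani, \emph{A mass transference
principle and the Duffin--Schaeffer conjecture for Hausdorff measures},
Ann. of Math. \textbf{164} (2006), 971--992.

\bibitem[Bo1]{Bou02} S.~Boucksom, \emph{On the volume of a line bundle},
Internat. J. Math. \textbf{13} (2002), 1043--1063.

\bibitem[Bo2]{Bou04} S.~Boucksom, \emph{Divisorial Zariski decompositions on
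compact complex manifolds}, Ann. Sci. \'Ecole Norm. Sup. \textbf{37} (2004),
45--76.

\bibitem[BDPP]{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u aun and
T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold
and varieties of negative Kodaira dimension}, J. Algebraic Geom.
\textbf{22} (2013), 201--248.

\bibitem[BFJ]{BFJ} S.~Boucksom, C.~Favre and M.~Jonsson,
\emph{Differentiability of volumes of divisors and a problem of Teissier},
J. Algebraic Geom. \textbf{18} (2009), 279--308.

\bibitem[CT]{CT} J.~Cao and V.~Tosatti, \emph{Regularity of the volume
function}, arXiv:2505.14495.

\bibitem[DF]{DF} N.-B.~Dang and C.~Favre, \emph{Spectral interpretations of
dynamical degrees and applications}, Ann. of Math. \textbf{194} (2021),
299--359.

\bibitem[FLT]{FLT} S.~Filip, J.~Lesieutre and V.~Tosatti, \emph{The volume of
a divisor and cusp excursions of geodesics in hyperbolic manifolds},
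arXiv:2312.01012.

\bibitem[HI]{HI} Y.~Hu and M.~N.~Ivaki, \emph{Centro-affine spectral geometry
of polytopes}, arXiv:2609.21670.

\bibitem[KLM]{KLM} A.~K\"uronya, V.~Lozovanu and C.~Maclean, \emph{Volume
functions of linear series}, arXiv:1008.3986.

\bibitem[Laz]{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I},
Springer, 2004.

\bibitem[LM]{LM} R.~Lazarsfeld and M.~Musta\c t\u a, \emph{Convex bodies
associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42}
(2009), 783--835.

\bibitem[Mag]{Mag} G.~Magn\'usson, \emph{The geometry of K\"ahler cones},
arXiv:1211.6934.

\bibitem[Mat]{Mat} P.~Mattila, \emph{Geometry of sets and measures in
Euclidean spaces}, Cambridge Univ. Press, 1995.

\bibitem[Mor]{Mor} D.~Morrison, \emph{On K3 surfaces with large Picard
number}, Invent. Math. \textbf{75} (1984), 105--121.

\bibitem[PT]{PT} J.~Palis and F.~Takens, \emph{Hyperbolicity and sensitive
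chaotic dynamics at homoclinic bifurcations}, Cambridge Univ. Press, 1993.

\bibitem[Roc]{Roc} R.~T.~Rockafellar, \emph{Convex analysis}, Princeton Univ.
Press, 1970.

\bibitem[Sul]{Sul} D.~Sullivan, \emph{The density at infinity of a discrete
group of hyperbolic motions}, Publ. Math. IH\'ES \textbf{50} (1979),
171--202.

\bibitem[Tos]{Tos} V.~Tosatti, \emph{Transcendental Morse inequality on
K\"ahler manifolds}, arXiv:2608.30153.

\bibitem[WN]{WN} D.~Witt Nystr\"om, \emph{Duality between the pseudoeffective
and the movable cone on a projective manifold}, with an appendix by
S.~Boucksom, J. Amer. Math. Soc. \textbf{32} (2019), 675--689.

\end{thebibliography}

\end{document}
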